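\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sha}{Sha}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\m}{\mathfrak m}
\newcommand{\q}{\mathfrak q}
\newcommand{\bpsi}{\overline\psi}
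\newcommand{\Ru}{R^{\mathrm{univ}}}
\newcommand{\Ro}{R^{\mathrm{ord}}}

\title{Logarithmically many Galois generators for even $K$-groups of abelian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a real abelian number field of conductor $N$, and let $k\ge 2$ be even. We show that the odd part of $K_{2k-2}(\cO_L)$ is generated, as a Galois module, by $O(\log kN)$ elements. For $k=2$ this is best possible up to a factor $\log\log N$. In particular, $K_{4n+2}(\Z)$ is generated by $O(\log(n+2))$ elements.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $L$ be an abelian number field of conductor $N$ and Galois group $G$, and let $k\ge2$ be an integer. The group $K_{2k-2}(\cO_L)$ is a finite $\Z[G]$-module. Write $\cK(L,k)$ for the summand of $K_{2k-2}(\cO_L)\otimes\Z[1/2]$ on which complex conjugation acts by $(-1)^k$. If $L$ is real and $k$ is even, this is the whole odd part.

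The order of $\cK(L,k)$ is governed by values of Dirichlet $L$-functions. Much less is known about its structure. Kurihara conjectured that $\cK(\Q,k)$ is cyclic \cite{Kur92}. Cyclicity fails for larger fields, and the problem is then to determine how quickly the number of generators can grow. For the tame kernel $K_2$, our main result determines the growth in $N$ up to a factor $\log\log N$.

\begin{theorem}\label{thm_main}
There are absolute constants $C,C'>0$ with the following properties.
\begin{enumerate}
\item For all $L$ and $k$, the $\Z[G]$-module $\cK(L,k)$ can be generated by at most $C\log(kN)$ elements.
\item For infinitely many real abelian fields $L$, the module $\cK(L,2)$ needs at least $C'\log N/\log\log N$ generators.
\end{enumerate}
\end{theorem}

The $2$-part of $K_{4n+2}(\Z)$ has order at most $2$ (see \cite{Wei05}), so we obtain:

\begin{corollary}
The group $K_{4n+2}(\Z)$ can be generated by $O(\log(n+2))$ elements.
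\end{corollary}

The earlier unconditional bounds known to us are polynomial in $k$ and $N$. The formula for the order gives $O(k[L:\Q]\log kN)$ generators. The approach through the cohomology of modular curves \cite{Kur92,HP92,WWE18} relates these groups to Eisenstein components of Hecke algebras. It gives cyclicity under ring-theoretic hypotheses, and otherwise a bound by the dimension of a space of cusp forms. We replace that dimension by its logarithm. For rank formulae in terms of class groups, and for explicit generators in some cyclotomic fields, see \cite{Bro92,GG09}. The second part of Theorem \ref{thm_main} is a standard application of genus theory, included to show that the first is nearly sharp.

The upper bound is deduced from the following statement.

\begin{theorem}\label{thm_cohomology}
There is an absolute constant $C$ with the following property. Let $p$ be an odd prime, let $k\ge2$, and let $\chi:(\Z/N\Z)^\times\to\overline\F_p^\times$ be a character with $\chi(-1)=(-1)^k$. Let $\Gamma_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $Np\infty$, and let $\omega$ be the mod $p$ cyclotomic character. Then
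\[ \dim_{\overline\F_p}H^1(\Gamma_S,\chi^{-1}\omega^{1-k})\le C\log(kN). \]
\end{theorem}

The bound depends neither on $p$ nor on the field of values of $\chi$. This is essential, since the only evident bound on the primes dividing $\#\cK(L,k)$ is at least exponential in $k[L:\Q]$.

Some limitations should be stated. We do not prove Kurihara's conjecture. We omit the prime $2$ and the summand of sign $(-1)^{k-1}$, because we use modularity theorems for odd two-dimensional representations in odd residue characteristic. The argument also gives nothing for $k=1$, the case of class groups.

The proof shows that a large cohomology group forces exponentially many cusp forms to be congruent to one Eisenstein series. It has three ingredients.
\begin{enumerate}
\item \emph{A graded deformation ring.} We deform the split representation $\chi\omega^{k-1}\oplus1$. Its centralizer is a torus, which grades the lifting ring $R$. The invariant part $R_0$ is generated by traces, and $R_{\pm1}$ are the off-diagonal modules familiar from the generalized matrix algebras of \cite{BC09,WWE18}. Galois cohomology counts generators and relations in each weight.
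\item \emph{Modularity.} Theorems of Skinner--Wiles \cite{SW99} and Pan \cite{Pan22} show that, with an ordinary condition at $p$, the ring $R_0$ is finite over $\Z_p$ and its irreducible points are modular. These points are reduced by \cite{NT23}. This bounds the rank of $R_1$ by a polynomial in $kN$.
\item \emph{Commutative algebra.} When the residual representation has finite centralizer, finiteness and a count of relations imply flatness. This idea is due to de Jong, B\"ockle and Khare--Wintenberger \cite{dJ01,KW09}; see \cite[\S5]{BHKT} for general groups. Our rings are not finite, but we show that the single piece $R_1$ is still flat. An inequality of Golod--Shafarevich type then shows that its rank is exponential in the number of generators of $R$.
\end{enumerate}

The paper is arranged as follows. In \S\ref{sec_notation} we collect facts about Galois cohomology. The commutative algebra, which is the main new step, occupies \S\ref{sec_invariants}. In \S\ref{sec_deformations} we construct the deformation rings, and in \S\ref{sec_modular} we compare them with modular forms. Theorem \ref{thm_cohomology} is proved in \S\ref{sec_bound} and Theorem \ref{thm_main} in \S\ref{sec_K}.

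\section{Notation and preliminaries}\label{sec_notation}

Throughout, $p$ is an odd prime and $E/\Q_p$ is a sufficiently large finite extension, with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We let $S$ be the set of primes dividing $Np$, so that $\#S\le1+\log_2N$. We write $\Gamma_\ell$ for the absolute Galois group of $\Q_\ell$, $I_p\subset\Gamma_p$ for inertia, $c\in\Gamma_S$ for a complex conjugation, and $\epsilon$ for the $p$-adic cyclotomic character. Dirichlet characters are viewed as Galois characters. We put $h^i=\dim H^i$. Implied constants are absolute.

\subsection{Galois cohomology}

We use the following standard facts \cite[Ch.~VII, VIII]{NSW}. Let $V$ be a finite-dimensional representation of $\Gamma_S$ over $\F$ or $E$. Then $H^i(\Gamma_S,V)=0$ for $i>2$, and
\begin{align}
h^1(\Gamma_S,V)-h^2(\Gamma_S,V)&=h^0(\Gamma_S,V)+\dim V^{c=-1},\label{eqn_global}\\
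h^1(\Gamma_p,V)-h^2(\Gamma_p,V)&=h^0(\Gamma_p,V)+\dim V.\label{eqn_local}
\end{align}
Let $\Sha^i(V)$ be the kernel of $H^i(\Gamma_S,V)\to\bigoplus_{\ell\in S}H^i(\Gamma_\ell,V)$. Then $\Sha^2(V)$ is dual to $\Sha^1(V^\vee(1))$. For $i=2$ the cokernel of this map is dual to $H^0(\Gamma_S,V^\vee(1))$. If $\dim V=1$, then $h^1(\Gamma_\ell,V)\le2$ and $h^2(\Gamma_\ell,V)\le1$ for all $\ell$.

\begin{lemma}\label{lem_soule}
Let $\eta:\Gamma_S\to E^\times$ have finite order, and let $k\ge2$.
\begin{enumerate}
\item The map $H^1(\Gamma_S,\eta\epsilon^{1-k})\to H^1(\Gamma_p,\eta\epsilon^{1-k})$ is injective.
\item We have $h^1(\Gamma_S,\eta\epsilon^{k-1})\le\#S+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Soul\'e's theorem \cite{Sou79} says that $H^2(\Gamma_S,\eta\epsilon^j)=0$ for all $\eta$ of finite order and all $j\ge2$. For $\ell\ne p$, local duality shows that $\eta\epsilon^{1-k}$ has no $\Gamma_\ell$-cohomology. The kernel in the first part is therefore $\Sha^1(\eta\epsilon^{1-k})$, which is dual to $\Sha^2(\eta^{-1}\epsilon^k)=0$. The second part follows from Soul\'e's theorem and (\ref{eqn_global}) if $k>2$, and from Kummer theory and the $S$-unit theorem if $k=2$.
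\end{proof}

\section{Invariant theory}\label{sec_invariants}

This section is pure commutative algebra. Let
\[ P=\cO\llbracket x_1,\dots,x_m,y_1,\dots,y_n,z_1,\dots,z_e\rrbracket, \]
and give the variables $x_i,y_i,z_i$ the weights $1,-1,0$ respectively. Let $P_w$ be the set of series all of whose monomials have weight $w$; we call its elements homogeneous. Then $P_0$ is a complete Noetherian local ring. The $P_0$-module $P_w$ is generated by the monomials of degree $|w|$ in the $x_i$ (if $w\ge0$) or in the $y_i$ (if $w\le0$).

By a \emph{graded ring} we mean a quotient $R$ of such a ring $P$ by a proper ideal with homogeneous generators. We write $R_w$ for the image of $P_w$.

\begin{proposition}\label{prop_algebra}
Suppose that $m,n\ge1$, and let
\[ R=P/(f_1,\dots,f_{m'},g_1,\dots,g_{n'},h_1,\dots,h_{e'}), \]
where $f_i,g_i,h_i\in\m_P$ have weights $1,-1,0$ respectively. Assume that:
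\begin{enumerate}
\item The $f_i$ and $g_i$ lie in $(\varpi)+\m_P^2$.
\item We have $m'\le m$, $n'\le n-1$, $e'\le e+1$ and $m'+n'+e'\le m+n+e-1$.
\item $R_0$ is a finite $\cO$-module.
\end{enumerate}
Then $R_1$ is free over $\cO$. If $\nu$ is its rank and $M=\max(m,n)$, then
\begin{equation}\label{eqn_exponential}
2(1+M\nu)\ge(1.08)^M(2/3)^{e+1}.
\end{equation}
In particular, $M=O(1+e+\log(1+\nu))$.
\end{proposition}

The next two subsections give the proof.

\subsection{Flatness in weight one}

We start with a well-known calculation for Segre products (compare \cite{GW78}).

\begin{lemma}\label{lem_depth}
We have $\depth_{P_0}P_w\ge m+n+e$ if $-m<w<n$, and $\depth_{P_0}P_n\ge n+e+1$.
\end{lemma}

\begin{proof}
Let $A=\F[x,y]$ be the polynomial ring in the $x_i$ and $y_i$. The sequence $\varpi,z_1,\dots,z_e$ is regular on $P_w$, and the quotient is the completion of $A_w$. The local cohomology of $A_w$ at the irrelevant ideal of $A_0$ is the weight $w$ part of $H^*_{(x)\cap(y)}(A)$. There is a Mayer--Vietoris sequence
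\[ H^j_{(x)}(A)\oplus H^j_{(y)}(A)\to H^j_{(x)\cap(y)}(A)\to H^{j+1}_{(x,y)}(A). \]
The last term vanishes unless $j=m+n-1$. The module $H^j_{(x)}(A)$ vanishes unless $j=m$. In that degree it is spanned by monomials with negative exponents in all the $x_i$ and non-negative exponents in the $y_i$, so its weights are at most $-m$. Similarly $H^j_{(y)}(A)$ vanishes unless $j=n$, and has weights at least $n$. Thus $\depth A_w\ge m+n-1$ for $-m<w<n$, and $\depth A_n\ge n$.
\end{proof}

Let $K_\bullet$ be the weight $1$ part of the Koszul complex of $P$ on the given relations. It is a complex of finite $P_0$-modules with $H_0(K_\bullet)=R_1$. The term $K_j$ is a direct sum of modules $P_{1-a+b}$, where
\[ j=a+b+d,\qquad 0\le a\le m',\quad 0\le b\le n',\quad 0\le d\le e'. \]
We claim that each summand has depth greater than $j$. By the second hypothesis, $-m<1-a+b\le n$. If $1-a+b<n$, then the depth is at least $m+n+e>j$. If $1-a+b=n$, then $a=0$ and $b=n-1$, so $j\le n+e$, while the depth is at least $n+e+1$. This proves the claim.

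Write $\m$ for the maximal ideal of $P_0$. We have shown that $H^j_\m(K_j)=0$ for all $j$, so the hypercohomology $\mathbb H^0_\m(K_\bullet)$ vanishes. Now consider the spectral sequence
\[ E_2^{i,-j}=H^i_\m(H_j(K_\bullet))\Longrightarrow\mathbb H^{i-j}_\m(K_\bullet). \]
Koszul homology is killed by the relations, so each $H_j(K_\bullet)$ is a finite $R_0$-module. By the third hypothesis it has dimension at most $1$. Only the columns $i=0,1$ can therefore be non-zero, and the spectral sequence degenerates. We conclude that $H^0_\m(R_1)=0$. Since $R_1$ is finite over $\cO$, this says that it is torsion-free, hence free.

\subsection{A lower bound for the rank}

Let $Q$ be any quotient of $\F\llbracket x,y\rrbracket$ by homogeneous elements. The ring $\gr Q$ attached to the $\m_Q$-adic filtration is a quotient of $\F[x,y]$, bigraded by the degrees $(i,j)$ in $x$ and $y$. For real numbers $0<\alpha,\beta<1$, set
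\[ H_Q=\sum_{i,j\ge0}\dim(\gr Q)_{i,j}\,\alpha^i\beta^j. \]
This series converges.

\begin{lemma}\label{lem_GS}
Let $i_0,j_0\ge0$, and let $f\in\m_Q^{i_0+j_0}$ have weight $i_0-j_0$. Then $H_{Q/(f)}\ge(1-\alpha^{i_0}\beta^{j_0})H_Q$.
\end{lemma}

\begin{proof}
For $i,j\ge0$, let $l_Q(i,j)$ be the dimension of the weight $i-j$ part of $Q/\m_Q^{i+j+1}$. Put $l_Q(i,j)=0$ if $i$ or $j$ is negative. Then $\sum l_Q(i,j)\alpha^i\beta^j=H_Q/(1-\alpha\beta)$. Considering multiplication by $f$ gives
\[ l_{Q/(f)}(i,j)\ge l_Q(i,j)-l_Q(i-i_0,j-j_0). \]
Multiply by $\alpha^i\beta^j$ and sum.
\end{proof}

Now take $Q=R/(\varpi,z_1,\dots,z_e)$. A monomial in $x$ and $y$ has degree congruent to its weight modulo $2$. By the first hypothesis, the images of the $f_i$ and $g_i$ in $\F\llbracket x,y\rrbracket$ therefore have order at least $3$. Those of the $h_i$ have order at least $2$. Repeated use of Lemma \ref{lem_GS} gives
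\[ H_Q\ge\frac{(1-\alpha^2\beta)^m(1-\alpha\beta^2)^n(1-\alpha\beta)^{e+1}}{(1-\alpha)^m(1-\beta)^n}. \]

Let $\lambda=\dim_\F Q_0$. Since $Q_0=\F+\sum_iy_iQ_1$ and $R_1$ is free of rank $\nu$, we have $\lambda\le1+n\nu$. The ring $\gr Q$ is spanned by products of an element of weight $0$ with a monomial in $x$ alone or in $y$ alone. Hence
\[ H_Q\le\lambda\bigl((1-\alpha)^{-m}+(1-\beta)^{-n}\bigr). \]
Comparing the two estimates, we find
\[ \lambda\bigl((1-\alpha)^m+(1-\beta)^n\bigr)\ge(1-\alpha^2\beta)^m(1-\alpha\beta^2)^n(1-\alpha\beta)^{e+1}. \]

If $n\le m/2$, take $\alpha=1/3$ and let $\beta\to1$. This gives
\[ \lambda\ge(4/3)^m(2/3)^{n+e+1}\ge\Bigl(\tfrac43\sqrt{\tfrac23}\Bigr)^m(2/3)^{e+1}\ge(1.08)^M(2/3)^{e+1}. \]
The case $m\le n/2$ is symmetric. Otherwise $\mu=\min(m,n)$ satisfies $\mu\ge M/2$ and $m+n\le3\mu$. Taking $\alpha=\beta=1/3$ then gives
\[ 2\lambda\ge\Bigl(\tfrac32\bigl(\tfrac{26}{27}\bigr)^3\Bigr)^\mu(8/9)^{e+1}\ge(4/3)^{M/2}(2/3)^{e+1}. \]
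In every case (\ref{eqn_exponential}) follows. This completes the proof of Proposition \ref{prop_algebra}.

\section{Galois representations and their deformation theory}\label{sec_deformations}

In this section we produce graded rings with the required numbers of relations. Let $\chi,k,N$ be as in Theorem \ref{thm_cohomology}. We also write $\chi$ for the Teichm\"uller lift, and set
\[ \psi=\chi\epsilon^{k-1},\qquad\bpsi=\chi\omega^{k-1},\qquad\overline\rho=\diag(\bpsi,1). \]
Thus $\psi(c)=-1$. In \S\S\ref{sec_deformations}--\ref{sec_modular} we make the following running assumptions, which will be arranged in \S\ref{sec_bound}:
\begin{itemize}
\item[(A)] $\bpsi\ne\omega^{\pm1}$ and $\bpsi^2\ne1$.
\item[(B)] If $k>2$, then $p\nmid N$ and $\bpsi|_{\Gamma_p}\notin\{1,\omega\}$.
\end{itemize}

\subsection{The universal ring}

Let $\Ru$ represent the continuous liftings $\rho=(\rho_{ij})$ of $\overline\rho:\Gamma_S\to\GL_2(\F)$ which satisfy
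\[ \det\rho=\psi,\qquad\rho(c)=\diag(-1,1). \]
Call a matrix over a graded ring \emph{adapted} if its diagonal entries have weight $0$, its lower left entry has weight $1$, and its upper right entry has weight $-1$. Products, inverses and limits of adapted matrices are adapted.

All liftings factor through a fixed topologically finitely generated quotient of $\Gamma_S$. We can construct $\Ru$ by assigning a generic adapted lifting to each generator, and imposing the group relations and the two displayed conditions. These equations are homogeneous. So $\Ru$ is a graded ring and the universal lifting is adapted.

The identities
\[ 2\rho_{22}(\gamma)=\tr\rho(\gamma)+\tr\rho(c\gamma),\qquad\rho_{12}(\gamma)\rho_{21}(\gamma')=\rho_{11}(\gamma\gamma')-\rho_{11}(\gamma)\rho_{11}(\gamma') \]
show that $\Ru_0$ is topologically generated by traces. The module $\Ru_1$ is generated over it by the elements $\rho_{21}(\gamma)$.

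Decompose $\ad^0\overline\rho=V_1\oplus V_0\oplus V_{-1}$ into its lower left, diagonal and upper right parts. Then $V_w=\F(\bpsi^{-w})$ for $|w|\le1$. We set $V_w=0$ for $|w|>1$.

\subsection{The ordinary condition}\label{sec_ordinary}

Suppose in this subsection that $\bpsi|_{\Gamma_p}\ne1$. Let $\mathcal D(A)$ be the set of liftings of $\overline\rho|_{\Gamma_p}$ to $A$ of the form
\[ \begin{pmatrix}1&0\\t&1\end{pmatrix}\begin{pmatrix}\psi\eta^{-1}&\eta b\\0&\eta\end{pmatrix}\begin{pmatrix}1&0\\-t&1\end{pmatrix}. \]
Here $t\in\m_A$, $\eta$ is an unramified lifting of the trivial character, and $b\in Z^1(\Gamma_p,A(\psi\eta^{-2}))$. If $\bpsi|_{\Gamma_p}=\omega$, then $\psi|_{\Gamma_p}=\epsilon$ by (B). In that case we also require $b$ to be finite, meaning that its class on $I_p$ comes from units by Kummer theory.

The permitted cocycles form a free $A$-module of rank $2$, compatibly with base change. If $\bpsi|_{\Gamma_p}\ne\omega$, this follows from (\ref{eqn_local}) and the vanishing of $H^2(\Gamma_p,\bpsi)$. For finite cocycles, see \cite[\S3.2]{KW09}. Therefore $\mathcal D$ is represented by a power series ring in four variables, of weights $1,0,-1,-1$. As $\bpsi|_{\Gamma_p}\ne1$, the lifting determines $(t,\eta,b)$, and this ring is a graded quotient of the local lifting ring.

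The condition $\mathcal D$ is stable under conjugation by matrices congruent to $1$. It defines tangent subspaces $L_w\subset H^1(\Gamma_p,V_w)$ with
\[ L_1=0,\qquad\dim L_0=\dim L_{-1}=1. \]
We let $\Ro$ be the graded quotient of $\Ru$ on which $\rho|_{\Gamma_p}$ lies in $\mathcal D$.

If $p\nmid N$, then the points of $\mathcal D$ in characteristic $0$ are crystalline. Indeed, an extension of this shape can fail to be crystalline only if $\psi\eta^{-2}=\epsilon$, and then the finiteness of $b$ excludes it.

\subsection{Presentations}

Let $R$ be $\Ru$ or $\Ro$. Write $R=P/I$, where the variables of $P$ map to homogeneous elements lifting a basis of $\m_R/(\varpi,\m_R^2)$. Then $I\subset(\varpi)+\m_P^2$. Let $r_w$ be the number of variables of weight $w$, and let $s_w=\dim(I/\m_PI)_w$. The ideal $I$ has a generating set with $s_w$ elements of each weight $w$.

\begin{proposition}\label{prop_presentation}
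We have $r_w=s_w=0$ if $|w|>1$. Moreover:
\begin{enumerate}
\item If $R=\Ru$, then $r_w=h^1(\Gamma_S,V_w)$ and $s_w\le r_w-1$ for $|w|\le1$.
\item If $R=\Ro$, then $s_1\le r_1$, $s_0\le r_0$, $s_{-1}\le r_{-1}-1$, and $h^1(\Gamma_S,V_1)\le r_1+2$.
\end{enumerate}
In both cases $r_0\le\#S$.
\end{proposition}

\begin{proof}
We follow Mazur's argument \cite{Maz89}, keeping track of weights. Each class in $H^1(\Gamma_S,V_w)$ has a unique representative vanishing at $c$. Hence $r_w=h^1(\Gamma_S,V_w)$ in the first case. In the second, $r_w$ is the dimension of the kernel of
\[ \phi_w:H^1(\Gamma_S,V_w)\to H^1(\Gamma_p,V_w)/L_w. \]
This gives $h^1(\Gamma_S,V_1)\le r_1+2$. The Kronecker--Weber theorem gives $r_0\le\#S$.

Choose a continuous set-theoretic lifting of $\rho$ to adapted matrices over $P/\m_PI$ of determinant $\psi$. Let $u$ be a linear functional on $(I/\m_PI)_w$, extended by zero to the other weights, and let $I_u\subset I$ be its kernel. The obstruction to lifting $\rho$ to $P/I_u$ is a class $o(u)$ depending linearly on $u$. It lies in $H^2(\Gamma_S,V_w)$, because the matrices are adapted.

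Suppose that $\rho$ lifts to $P/I_u$, with the lifting in $\mathcal D$ at $p$ if $R=\Ro$. After conjugation we may assume that the lifting sends $c$ to $\diag(-1,1)$. It then defines a section of $P/I_u\to R$. This section is surjective on relative cotangent spaces, so it is an isomorphism and $u=0$. For $R=\Ru$ we conclude that $s_w\le h^2(\Gamma_S,V_w)$, and (\ref{eqn_global}) gives the result.

Now let $R=\Ro$. Since $\mathcal D$ is represented by a graded power series ring, $\rho|_{\Gamma_p}$ has an adapted lifting in $\mathcal D(P/\m_PI)$. Thus $o(u)$ is trivial on $\Gamma_p$. If $o(u)=0$, compare an adapted global lifting with this local one. The difference gives an element of $\coker\phi_w$, again linear in $u$. If this element vanishes, then the global lifting can be modified to lie in $\mathcal D$, so $u=0$. Therefore
\[ s_w\le\dim\coker\phi_w+\dim\ker\bigl(H^2(\Gamma_S,V_w)\to H^2(\Gamma_p,V_w)\bigr). \]
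The map on $H^2$ is surjective, since $H^0(\Gamma_S,V_w^\vee(1))=0$ by (A). For $|w|\le1$, equations (\ref{eqn_global}) and (\ref{eqn_local}) now give
\[ r_w-s_w\ge1-\bigl(h^0(\Gamma_p,V_w)+1\bigr)+\dim L_w. \]
The right side is $0,0,1$ for $w=1,0,-1$ respectively.
\end{proof}

\section{Modular forms}\label{sec_modular}

We keep the notation and assumptions of \S\ref{sec_deformations}. Our aim is to bound the ranks of the graded pieces from above. Call a two-dimensional representation over a ring \emph{ordinary} if it has a $\Gamma_p$-stable direct summand of rank one such that $I_p$ acts trivially on the quotient.

\subsection{Summary of the results used}

\begin{theorem}[Skinner--Wiles, Pan]\label{thm_pan}\leavevmode
\begin{enumerate}
\item Let $\F'/\F$ be finite, and let $\rho:\Gamma_S\to\GL_2(\F'\llbracket T\rrbracket)$ be a continuous lifting of $\overline\rho$ with determinant $\bpsi$. Suppose that $\rho$ is ordinary, with unramified quotient lifting the trivial character. Then $\tr\rho$ takes values in $\F'$.
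\item Let $\rho:\Gamma_S\to\GL_2(\overline\Q_p)$ be continuous, irreducible and ordinary, with determinant $\psi$ and semisimplified reduction $\overline\rho$. Then $\rho$ is attached to a cuspidal newform of weight $k$.
\end{enumerate}
\end{theorem}

This is the case $F=\Q$ of the theorems in \cite[\S5.1]{Pan22} (if $\bpsi|_{\Gamma_p}\ne1$) and \cite[\S6.1]{Pan22} (if $\bpsi|_{\Gamma_p}=1$), which extend \cite{SW99}. They assert the second part, and that the ordinary pseudodeformation ring with determinant $\psi$ is finite over the Iwasawa algebra recording the action of $I_p$ on one of the two local characters. In the first part, the resulting map to $\F'\llbracket T\rrbracket$ kills the maximal ideal of the Iwasawa algebra. Its image is therefore finite, so lies in $\F'$.

\begin{theorem}[Newton--Thorne]\label{thm_NT}
Let $\rho_f$ be a $p$-adic representation of $\Gamma_S$ attached to a newform of weight at least $2$ without complex multiplication. Then every first-order deformation of $\rho_f$ which is de Rham at $p$ is trivial.
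\end{theorem}

The vanishing of $H^1_f(\Q,\ad\rho_f)$ is proved in \cite{NT23}. This group equals the group of classes which are de Rham at $p$, because the local components of $f$ are generic; see \cite[\S1]{NT23}.

\subsection{Finiteness of the ring of invariants}

\begin{lemma}\label{lem_finite}
Let $R$ be a graded quotient of $\Ru$. Suppose that for every local $\cO$-algebra map $R\to\F'\llbracket T\rrbracket$, the resulting representation satisfies the hypotheses of the first part of Theorem \ref{thm_pan} after a finite extension of $\F'((T))$. Then $R_0$ is finite over $\cO$.
\end{lemma}

\begin{proof}
Otherwise $R_0/(\varpi)$ has positive dimension, so its maximal ideal contains an element $a$ which is not nilpotent. Since $R_0/(\varpi)\subset R/(\varpi)$, there is a prime of $R/(\varpi)$ of dimension one which does not contain $a$. Normalizing the quotient gives a map $R\to\F'\llbracket T\rrbracket$ under which $a$ is not constant. But $R_0$ is topologically generated by traces, so this contradicts Theorem \ref{thm_pan}.
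\end{proof}

\subsection{The generic fibre}

\begin{proposition}\label{prop_generic}
Let $R$ be a graded quotient of $\Ru$, and put $\cR=\bigoplus_wR_w[1/p]$. Assume that:
\begin{enumerate}
\item $R_0$ is finite over $\cO$.
\item The universal representation is ordinary over $\cR$.
\item If $p\nmid N$, every $\overline\Z_p$-point of $R$ is crystalline at $p$.
\end{enumerate}
Then for $w=0,1,2$ we have
\[ \dim_E\cR_w\le B,\qquad\text{where }B=kN^3+2N(\#S+1)^2. \]
\end{proposition}

\begin{proof}
The ring $\cR_0$ is a finite $E$-algebra. Let $\q$ be one of its maximal ideals, with residue field $E'$ and local ring $A$. We distinguish two cases.

\emph{Case 1: $\cR_1\cR_{-1}\not\subset\q$.} Then $\cR_\q$ contains a unit $U$ of weight $1$, so $\cR_\q=A[U^{\pm1}]$. In particular, each $(\cR_w)_\q$ is free of rank one over $A$. Setting $U=1$ gives a continuous ordinary representation $\rho_A:\Gamma_S\to\GL_2(A)$, whose traces generate $A$.

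Its reduction $\rho_\q$ is absolutely irreducible, because $\rho_\q(c)=\diag(-1,1)$ and neither off-diagonal entry vanishes identically. By Theorem \ref{thm_pan}, it is attached to a newform $f$ of weight $k$ and character $\chi$. If $f$ had complex multiplication, then $\bpsi\oplus1$ would be invariant under a non-trivial quadratic twist, contrary to (A).

Any $E'$-algebra map $A\to E'[\delta]/(\delta^2)$ gives an ordinary deformation of $\rho_\q$ with determinant $\psi$. Since $k\ge2$, it is potentially semistable at $p$ \cite{PR94}, and so trivial by Theorem \ref{thm_NT}. As traces generate $A$, it follows that $A=E'$.

We claim that the level of $f$ divides $N^2$. At a prime $\ell\ne p$ dividing $N$, the Swan conductor of $\rho_\q$ equals that of $\chi$, which is at most $v_\ell(N)-1$. So the conductor exponent is at most $v_\ell(N)+1$. At $p$, the semisimplified Weil--Deligne representation is the sum of an unramified character and a tame one, so the exponent is at most $1$. It remains to see that it is $0$ if $p\nmid N$. The products $x_iy_j$ have topologically nilpotent image in $E'$. After rescaling $U$ in a finite extension of $E'$, the same is true of all the $x_i$ and $y_j$. Thus a conjugate of $\rho_\q$ is a $\overline\Z_p$-point of $R$, and is crystalline. This proves the claim.

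Distinct embeddings of these residue fields in $\overline\Q_p$ give distinct newforms. The total contribution of Case 1 to $\dim_E\cR_w$ is therefore at most $\dim S_k(\Gamma_0(N^2),\chi)\le kN^3$.

\emph{Case 2: $\cR_1\cR_{-1}\subset\q$.} Modulo $\q$, the diagonal entries are characters $\chi_1,\chi_2$ with $\chi_1\chi_2=\psi$. An $\cR_0$-linear map $u:\cR_1\to E'$ defines a ring homomorphism $\cR\to E'[\delta]/(\delta^2)$ which kills all weights other than $0$ and $1$. We obtain an ordinary representation
\[ \begin{pmatrix}\chi_1&0\\ \delta\chi_1b_u&\chi_2\end{pmatrix},\qquad b_u\in Z^1(\Gamma_S,\chi_2\chi_1^{-1}). \]
The map $u\mapsto[b_u]$ is injective, since $b_u(c)=0$ and the entries $\rho_{21}(\gamma)$ generate $\cR_1$. By ordinarity, exactly one of $\chi_1,\chi_2$ is unramified at $p$, and that character has finite order.

Suppose that it is $\chi_2$. The stable line must then reduce modulo $\delta$ to the first coordinate line. This means that $b_u|_{\Gamma_p}$ is a coboundary. The first part of Lemma \ref{lem_soule} gives $u=0$, so $(\cR_1)_\q=0$ by Nakayama's lemma. If instead $\chi_1$ is unramified at $p$, the same argument with the coordinates exchanged gives $(\cR_{-1})_\q=0$. In this case the second part of Lemma \ref{lem_soule} shows that $(\cR_1)_\q$ is generated by $\#S+1$ elements.

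In either case the projection $\cR_\q\to A$ is a ring homomorphism, and gives an ordinary representation $\rho_{11}\oplus\rho_{22}$ over $A$. As $\chi_1\ne\chi_2$ on $\Gamma_p$, its stable line is a coordinate line. Hence one of the characters $\rho_{ii}$ is unramified at $p$. After division by the Teichm\"uller lift of its residual character, it factors through the maximal pro-$p$ quotient $\Delta$ of $\prod_{\ell\in S-\{p\}}\Z_\ell^\times$. This group has order at most $N$.

For each $i$, the product of the rings $A$ of this type is generated by the values of $\rho_{ii}$, so is a quotient of $E[\Delta]$. Case 2 therefore contributes at most $2N$ to $\dim_E\cR_0$, and at most $2N(\#S+1)^w$ to $\dim_E\cR_w$ for $w\ge0$.
\end{proof}

\section{A bound for Galois cohomology}\label{sec_bound}

In this section we prove Theorem \ref{thm_cohomology}. With $\bpsi=\chi\omega^{k-1}$, we must show that $h^1(\Gamma_S,\bpsi^{-1})=O(\log kN)$.

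\subsection{Reductions}

If $p\le k$ or $p\mid N$, replace $(\chi,k,N)$ by $(\chi\omega^{k-2},2,Np)$. This changes neither $\bpsi$ nor $S$, and multiplies $\log kN$ by at most $3$. If $p>k>2$ and $p\nmid N$, then $\bpsi|_{I_p}=\omega^{k-1}$ is neither $1$ nor $\omega$. We can therefore assume (B).

Suppose that (A) fails. We have
\[ h^1(\Gamma_S,\bpsi^{-1})\le\dim\Sha^1(\bpsi^{-1})+2\#S. \]
The first term is at most the rank of the $\bpsi^{-1}$-part of the $p$-class group of the field cut out by $\bpsi$. If $\bpsi=\omega^{\pm1}$, this part vanishes by the theorems of Stickelberger and Herbrand \cite[\S6.3]{Was97}, since $B_2=1/6$. If $\bpsi$ is quadratic, then either $p\mid N$ or $p-1$ divides $2(k-1)$. The field is then imaginary quadratic of conductor at most $2kN$. Its class number is at most $2kN$, so the rank is $O(\log kN)$.

We now assume both (A) and (B).

\subsection{The case $\bpsi|_{\Gamma_p}\ne1$}

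Let $R=\Ro$. By Lemma \ref{lem_finite}, $R_0$ is finite over $\cO$. Use the presentation of Proposition \ref{prop_presentation}, with $(m,n,e)=(r_1,r_{-1},r_0)$. We have $n\ge1$ and $h^1(\Gamma_S,\bpsi^{-1})\le m+2$, so we may assume that $m\ge1$.

There are at most $m$, $n-1$ and $e$ relations of weights $1$, $-1$ and $0$. Thus Proposition \ref{prop_algebra} applies. By \S\ref{sec_ordinary}, so does Proposition \ref{prop_generic}, and it gives $\nu\le B$. Hence
\[ m=O(1+\#S+\log(1+B))=O(\log kN). \]

\subsection{The case $\bpsi|_{\Gamma_p}=1$}

Here $k=2$ and $p\mid N$. The stable line is no longer determined by the representation, so we impose reducibility at $p$ by an equation of weight $0$.

Every lifting of $\overline\rho|_{\Gamma_p}$ factors through the maximal pro-$p$ quotient of $\Gamma_p$. By local class field theory, this group is topologically generated by a Frobenius element $\varphi$ and an element $\sigma\in I_p$ corresponding to a generator of $1+p\Z_p$. A character of it which is trivial on $\sigma$ is unramified. Set
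\[ \kappa=\det\bigl(\rho(\sigma)\rho(\varphi)-\rho(\varphi)\rho(\sigma)\bigr)\in\Ru_0,\qquad R^{\mathrm{red}}=\Ru/(\kappa). \]
Over an algebraically closed field, $\kappa$ vanishes exactly when $\rho(\sigma)$ and $\rho(\varphi)$ have a common eigenvector. We make $R^{\mathrm{red}}$ into an $\cO\llbracket s\rrbracket$-algebra by $s\mapsto\tr\rho(\sigma)-2$.

At a point of $R^{\mathrm{red}}/(s)$ over $\F'\llbracket T\rrbracket$, the representation $\rho|_{\Gamma_p}$ becomes reducible over a finite extension, and $\rho(\sigma)$ is unipotent. Lemma \ref{lem_finite} therefore applies to $R^{\mathrm{red}}/(s)$. It follows that $R^{\mathrm{red}}_0$, and hence each $R^{\mathrm{red}}_w$, is finite over $\cO\llbracket s\rrbracket$.

Let $\nu$ be the generic rank of $R^{\mathrm{red}}_1$. For all but finitely many $s_0\in\varpi\cO$, the weight $1$ part of $R=R^{\mathrm{red}}/(s-s_0)$ has $\cO$-rank $\nu$. Fix such an $s_0$. We present $R$ by adding two relations of weight $0$ to the presentation of $\Ru$. By Proposition \ref{prop_presentation}, we have $m=h^1(\Gamma_S,\bpsi^{-1})\ge1$ and $n\ge1$, and there are at most $m-1$, $n-1$ and $e+1$ relations of weights $1$, $-1$ and $0$. Proposition \ref{prop_algebra} gives
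\[ m=O(1+\#S+\log(1+\nu)). \]
The following lemma therefore completes the proof of Theorem \ref{thm_cohomology}.

\begin{lemma}
We have $\nu\le5B$.
\end{lemma}

\begin{proof}
Let $\Lambda=\cO\llbracket a-1\rrbracket$ and $a'=\psi(\sigma)a^{-1}$. The map $s\mapsto a+a'-2$ makes $\Lambda$ a finite extension of $\cO\llbracket s\rrbracket$. Put $R'=R^{\mathrm{red}}\otimes_{\cO\llbracket s\rrbracket}\Lambda$. Then $R'_1$ has generic rank $\nu$ over $\Lambda$, and $\rho(\sigma)$ has characteristic polynomial $(X-a)(X-a')$.

Let $J\subset R'$ be the ideal generated by the four entries of the adapted matrix
\[ (\rho(\sigma)-a)\,\rho(\varphi)\,(\rho(\sigma)-a'). \]
Define $J'$ in the same way with $a$ and $a'$ exchanged. The involution $a\leftrightarrow a'$ of $\Lambda$ shows that $(R'/J)_w$ and $(R'/J')_w$ have the same generic rank, say $\nu_w$.

After inverting the non-zero element $a-a'\in\Lambda$, we can locally diagonalize $\rho(\sigma)$. In such a basis, $J$ and $J'$ are generated by the two off-diagonal entries of $\rho(\varphi)$, and $\kappa$ is a unit times their product. Hence $JJ'=0$ after inverting $a-a'$. The generators of $J$ have weights $0,0,1,-1$, so $J_1$ has generic rank at most $2\nu_1+\nu_0+\nu_2$. This gives
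\[ \nu\le3\nu_1+\nu_0+\nu_2. \]

The generic rank of a finite $\Lambda$-module is at most the dimension of any of its fibres. We use the fibre at $a'=1$, $a=\psi(\sigma)$. The ring $R'/(J,a'-1)$ is a graded quotient of $\Ru$ whose weight $0$ part is finite over $\cO$. Since $\psi(\sigma)\ne1$, the element $a-a'$ becomes a unit in it once $p$ is inverted. The $a$-eigenline of $\rho(\sigma)$ is then $\Gamma_p$-stable, and $\sigma$ acts trivially on the quotient. So the representation is ordinary. As $p\mid N$, Proposition \ref{prop_generic} applies and gives $\nu_w\le B$ for $w=0,1,2$.
\end{proof}

\section{Application to $K$-groups}\label{sec_K}

We can now prove Theorem \ref{thm_main}.

\subsection{The upper bound}

The ring $\Z_p[G]$ is a product of local rings. By Nakayama's lemma, the minimal number of generators of $\cK(L,k)$ is the maximum of
\[ \dim_{\overline\F_p}\Hom_G(X,\chi),\qquad X=K_{2k-2}(\cO_L)\otimes\Z_p, \]
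over odd primes $p$ and characters $\chi:G\to\overline\F_p^\times$ with $\chi(c)=(-1)^k$. Fix $p$ and $\chi$.

By the Quillen--Lichtenbaum conjecture, a consequence of the work of Rost and Voevodsky, the \'etale Chern character identifies $X$ with $H^2(\cO_L[1/p],\Z_p(k))$; see \cite{Wei05}. Localization gives an exact sequence
\[ 0\to X\to X_S\to\bigoplus_{\ell\in S-\{p\}}\Ind_{G_\ell}^GZ_\ell\to0. \]
Here $X_S=H^2(\cO_L[1/Np],\Z_p(k))$ and $G_\ell\subset G$ is the decomposition group. The group $Z_\ell=H^1(\F_v,\Z_p(k-1))$, where $\F_v$ is the residue field at a place $v\mid\ell$, is finite cyclic.

The group $G_\ell$ is a quotient of $\Q_\ell^\times$, so is generated by three elements. Thus $Z_\ell$ is the quotient of $\Z_p[G_\ell]$ by an ideal with four generators, and $\Ext^1_{\Z_p[G]}(\Ind_{G_\ell}^GZ_\ell,\chi)$ has dimension at most $4$. Consequently
\[ \dim\Hom_G(X,\chi)\le\dim\Hom_G(X_S,\chi)+4\#S. \]

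By Shapiro's lemma and the right exactness of $H^2(\Gamma_S,-)$, the space $\Hom_G(X_S,\chi)$ is dual to $H^2(\Gamma_S,\chi^{-1}\omega^k)$. Global duality gives
\[ h^2(\Gamma_S,\chi^{-1}\omega^k)\le\dim\Sha^1(\chi\omega^{1-k})+\#S\le h^1(\Gamma_S,\chi\omega^{1-k})+\#S. \]
This is $O(\log kN)$ by Theorem \ref{thm_cohomology}, applied to $\chi^{-1}$. The first part of Theorem \ref{thm_main} follows.

\subsection{The lower bound}

Let $\ell_1,\dots,\ell_t$ be the first $t$ primes congruent to $1$ modulo $3$, and let $L$ be a cyclic cubic field of conductor $N=\ell_1\cdots\ell_t$. Then $L$ is real, and $t\sim\log N/\log\log N$ as $t\to\infty$.

We have $K_2(\cO_L)/3\cong H^2(\cO_L[1/3],\mu_3^{\otimes2})$. By global duality over $L$, and since $\mu_3^{\otimes-1}\cong\mu_3$, its dimension is at least that of the space $W$ of classes in $L^\times/(L^\times)^3$ which are unramified outside $3$ and locally trivial above $3$.

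Each $\ell_i$ is totally ramified in $L$, so its class is unramified outside $3$. These $t$ classes are independent, since a normal cubic field contains no irrational cube root of a rational number. Being a cube in $\Z_3^\times$ is one linear condition on their span. Hence $\dim W\ge t-1$. As $\#G=3$, the module $\cK(L,2)$ needs at least $(t-1)/3$ generators. This proves the second part of Theorem \ref{thm_main}.

\end{document}
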